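\documentclass[12pt,leqno,a4paper]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\WF}{\operatorname{WF}_a}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\im}{\operatorname{Im}}

\title{Unique Continuation along Light Rays for Wave Equations in Generic Media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for a generic smooth Riemannian metric or sound speed in dimension $n\geq2$, a local solution of the wave equation which vanishes near two points of a light ray vanishes near the whole segment between them. At one of the two points analyticity in time is enough. It follows that, on a generic closed manifold, the minimal time needed to attain a single eigenfunction by a localized control is the geometric control time, apart from the usual borderline case of rays grazing the control region. It also follows that, in a generic unbounded medium, a compactly supported initial pressure is determined by the wave in one arbitrarily small region of space-time, observed late enough.
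\end{abstract}

\section{Introduction}\label{sec:intro}

Which states of a vibrating body can be produced by a localized force is one of the oldest questions in the control of partial differential equations. A model case is the following. Let $(M,g)$ be a closed connected Riemannian manifold, $\omega\subset M$ a nonempty open set and $T>0$. Given a control $h\in L^2((0,T)\times\omega)$, extended by zero, let $u$ solve
\begin{equation}\label{control}
\left\{\begin{array}{ll}
\partial_t^2u-\Delta_gu=h, & \hbox{in } (0,T)\times M,\\[2mm]
u(0)=\partial_tu(0)=0, & \hbox{in } M.
\end{array}\right.
\end{equation}
The state $(u(T),\partial_tu(T))$ is then called attainable. If every geodesic of length $T$ meets $\omega$, all states of finite energy are attainable \cite{RT}, \cite{BLR}, and this \emph{geometric control condition} is essentially necessary \cite{BLR}, \cite{BG}. Its necessity is proved with waves whose frequency tends to infinity, so it gives no information on any particular target. Without the condition, the attainable states are still dense as soon as $T>2\max_M\operatorname{dist}(\cdot,\omega)$ \cite{Ta}, and the cost of the approximation is known \cite{Le}, \cite{Ro}, \cite{LL}.

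Between these two properties lies \emph{spectral controllability}, that is, the exact attainability of the eigenfunctions of $\Delta_g$; see \cite{AI}. The problem is to find the pairs $(\omega,T)$ for which it holds. Haraux proved it for a rectangle controlled from a strip \cite{Ha1}, and Allibert proved that sufficiently analytic states are attainable on a cylinder and on certain surfaces of revolution \cite{Al1}, \cite{Al2}. In these examples some rays never meet the control region, and the proofs separate the variables. For general geometries Dehman, Ervedoza and Zuazua \cite{DEZ} control exactly the part of the state which is seen by the rays, leaving the rest free. To our knowledge the minimal time of spectral controllability has remained undetermined outside special geometries. Here we determine it for generic metrics, simultaneously for all $\omega$: \textit{if one geodesic of length $T$ misses $\overline\omega$, then no eigenfunction is attainable in time $T$} (Corollary \ref{CorControl}). The separable examples are therefore exceptional.

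This is a consequence of a local unique continuation property, which is our main result (Theorem \ref{MainTheo}). In a generic smooth medium, let $u$ be a solution near a segment of a light ray, and let $u$ be analytic in time near the two ends. Then the segment is either contained in the support of $u$ or disjoint from it. The theorems of Holmgren and Tataru carry the zeros of a wave across noncharacteristic surfaces, and starting from two small neighborhoods they cannot fill a long segment. Indeed the statement is false in Euclidean space, where a thin plane wave can cross the ray between its ends; for uniqueness from two time levels in that case see \cite{WY}. The theorem can be regarded as a strong form of the failure of Huygens' principle. The classical theory of tails and lacunas \cite{ABG}, \cite{Gu} deals with the fundamental solution, while here the tail cannot be cancelled by any choice of the wave.

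A second consequence concerns the inverse source problem of thermoacoustic tomography. The uniqueness theorems of Finch, Patch and Rakesh \cite{FPR} and of Stefanov and Uhlmann \cite{SU} use a record of the wave over a time interval starting at $t=0$. We show that in a generic medium an arbitrarily short final portion of the record, on an arbitrarily small open set, is enough (Corollaries \ref{CorSource} and \ref{CorRecord}).

Three ingredients enter the proof.

\textit{(a) Reflection of analytic singularities at a weak interface.} We modify an analytic metric in a small ball, in such a way that only the derivatives of some high order jump across its boundary. By means of Sj\"ostrand's analytic WKB method and FBI transforms \cite{Sj} we show that the reflection coefficient of this interface is an elliptic analytic symbol, however high the order is. Hence the analytic regularity of a wave along one ray on each side implies the microlocal analyticity of its Cauchy data (Theorem \ref{reflection}).

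\textit{(b) A support theorem in the time direction.} The conormals to the support of a distribution belong to its analytic wave front set \cite{Ho1}, \cite{Ho2}. We combine this fact with (a), in the way in which Boman and Quinto \cite{BQ} combined it with the analytic regularity of Radon transforms. A wave which enters or leaves the ball, however smoothly, must have an analytic singularity on a ray close to the given one. This is excluded by the assumption at the ends (Proposition \ref{prop-ball}).

\textit{(c) A category argument.} The metrics which admit a counterexample with prescribed bounds form a closed set. The modification in (a) can be made small in any fixed $C^m$ norm, and so (b) excludes a counterexample at an interior point of this set.

The paper is arranged in the following way.

Section \ref{sec:notation} fixes the notation.

Section \ref{sec:main} contains the statements of Theorem \ref{MainTheo} and of its corollaries.

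Section \ref{sec:prelim} recalls the known results that we need (Subsection \ref{sub:known}) and states the reflection theorem (Subsection \ref{sub:refl}) and a lemma on closed geodesics (Subsection \ref{sub:geod}).

Theorem \ref{MainTheo} is proved in Section \ref{sec:proof} and the corollaries in Section \ref{sec:cor}.

The results of Subsections \ref{sub:refl} and \ref{sub:geod} are proved in the Appendix (Section \ref{sec:app}).

\section{Notation and Definitions}\label{sec:notation}

Throughout, $M$ is a connected smooth manifold without boundary, of dimension $n\geq2$, not necessarily compact. We fix on $M$ a compatible real analytic structure, and \emph{analytic} means real analytic. Sobolev norms on relatively compact subsets of $\R\times M$ are taken with respect to a fixed auxiliary metric. Given a Riemannian metric $g$, we denote by $d_g$ its distance, by $B_r(x)$ its open balls and by $e^\flat$ the covector associated with a vector $e$. The analytic wave front set of a distribution $u$ is denoted by $\WF(u)$.

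\begin{definition}[\textbf{light segment}]
A \emph{light segment} of $g$ is a curve $\Gamma(t)=(t,\gamma(t))$, $t\in[a,b]$, where $a<b$ and $\gamma$ is a unit speed geodesic. The geodesic may have conjugate points and may intersect itself. We also write $\Gamma$ for the image of the curve.
\end{definition}

\begin{definition}[\textbf{analyticity in time}]
A distribution $u$ is \emph{analytic in time} at $p\in\R\times M$ if there are a neighborhood $O$ of $p$ and a number $K$ such that
\begin{equation}\label{timean}
\|\partial_t^ku\|_{L^2(O)}\leq K^{k+1}k!,\qquad k=0,1,2,\ldots
\end{equation}
\end{definition}

In particular $u$ is analytic in time at every point outside its support.

\begin{definition}[\textbf{analytic symbol}]
An \emph{analytic symbol} of order $m$ is a formal series $\sum_{k\geq0}\lambda^{m-k}q_k$, where the $q_k$ are holomorphic in a common complex neighborhood of a given point and $|q_k|\leq C^{k+1}k!$. It is \emph{elliptic} if $q_0$ does not vanish at that point. We identify the series with its sum over $k\leq\lambda/C'$, with $C'$ large. A change of $C'$ alters the sum by $O(e^{-c\lambda})$.
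\end{definition}

The letters $c$ and $C$ stand for positive constants independent of the large parameter $\lambda$, not necessarily the same at each occurrence.

\section{Continuation along Light Rays: The Main Theorem}\label{sec:main}

\noindent{\it i) The class of media.}

We let $\M$ be either of the following classes. To each $g\in\M$ we attach a density $\mu_g$, and to the class a number $\kappa\geq1$.
\begin{itemize}
\item[(I)] $\M$ is the set of all smooth Riemannian metrics on $M$, $\mu_g$ is the Riemannian density and $\kappa=n/2$.
\item[(II)] $M$ is a domain in $\R^n$, numbers $0\leq \mathsf c_-<\mathsf c_+\leq\infty$ are given, and $\M$ is the set of metrics $g=\mathsf c^{-2}dx^2$ with a smooth sound speed $\mathsf c$ such that $\mathsf c_-<\mathsf c<\mathsf c_+$. Here $\mu_g=\mathsf c^{-2}dx$ and $\kappa=1$.
\end{itemize}
We give $\M$ the topology of $C^\infty$ convergence on compact sets. It is a $G_\delta$ subset of a Fr\'echet space, hence a Baire space, and its residual subsets are dense. The analytic metrics are dense in $\M$ by the approximation theorems of Whitney and Grauert--Remmert, see \cite[Chapter 2, Section 5]{Hi}.

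\medskip
\noindent{\it ii) The wave operator.}

In local coordinates we set
\[
A_g=\mu_g^{-1}\sum_{j,k}\partial_j\left(\mu_g\,g^{jk}\partial_k\right),\qquad P_g=\partial_t^2-A_g.
\]
Thus $A_g=\Delta_g$ in case (I) and $A_g=\mathsf c^2\Delta$ in case (II). For a positive function $\theta\in C^1(M)$ we have $\mu_{\theta g}=\theta^\kappa\mu_g$, so that
\begin{equation}\label{conformal}
\theta P_{\theta g}u=\theta\,\partial_t^2u-A_gu-(\kappa-1)\,g(\nabla\log\theta,\nabla u).
\end{equation}

\begin{theo}\label{MainTheo}
There is a residual set $\G\subset\M$ with the following property. Let $g\in\G$, let $\Gamma:[a,b]\to\R\times M$ be a light segment of $g$, and let $u$ be a distribution which satisfies $P_gu=0$ in a neighborhood of $\Gamma$ and is analytic in time at $\Gamma(a)$ and at $\Gamma(b)$. Then
\[
\hbox{either}\quad\Gamma\subset\supp u\quad\hbox{or}\quad\Gamma\cap\supp u=\emptyset.
\]
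In particular, a solution which vanishes near both ends of $\Gamma$ vanishes near all of $\Gamma$.
\end{theo}

The set $\G$ does not depend on the segment, on the neighborhood or on the solution.

For $E\subset M$ let $L(E)\in[0,\infty]$ be the supremum of the lengths of the geodesic segments contained in $M\setminus E$. If $M$ is compact, a state $(u_0,u_1)$ is called \emph{spectrally analytic} when $u_0$ and $u_1$ belong to the domain of $e^{s\sqrt{-\Delta_g}}$ for some $s>0$. This includes all pairs of finite sums of eigenfunctions.

\begin{cor}[\textbf{spectral controllability}]\label{CorControl}
In case (I), let $M$ be compact and $g\in\G$. Let $\omega\subset M$ be any nonempty open set and let $0<T<L(\overline\omega)$. Then

\noindent i) the only spectrally analytic state attainable in \eqref{control} is $(0,0)$;

\noindent ii) for no eigenfunction $\phi$ of $\Delta_g$ is there a constant $C$ such that
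\begin{equation}\label{indiv}
\left|\int_Mv(T)\,\phi\,d\mu_g\right|\leq C\|v\|_{L^2((0,T)\times\omega)}
\end{equation}
for all smooth solutions of $P_gv=0$ in $\R\times M$.
\end{cor}

\begin{rem}
For $T>L(\omega)$ every state in $H^1\times L^2$ is attainable \cite{RT}, \cite{BLR}. Hence, if $L(\omega)=L(\overline\omega)$, the minimal time for attaining any one eigenfunction equals the minimal time of exact controllability. The equality $L(\omega)=L(\overline\omega)$ is the rule. Indeed, if $\omega_r$ is the open $r$-neighborhood of a nonempty set, then $L(\overline{\omega_r})\leq L(\omega_r)\leq L(\overline{\omega_{r'}})$ for $r'<r$, so by monotonicity it holds for all but countably many $r$. If a complete geodesic misses $\overline\omega$, then ii) excludes, for every $T$, all observability inequalities with positive weights on the Fourier coefficients, however fast the weights decay.
\end{rem}

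\begin{cor}[\textbf{inverse source problem}]\label{CorSource}
Let $g\in\G$ be complete, let $f$ be a compactly supported distribution and let $u$ solve
\[
P_gu=0\ \hbox{ in }\R\times M,\qquad u(0)=f,\quad\partial_tu(0)=0.
\]
Let $t_1>0$, $x_1\in M$, and assume that some point at distance $t_1$ from $x_1$ lies outside $\supp f$. If $u$ vanishes near $(t_1,x_1)$, then $f$ vanishes near $\overline{B_{t_1}(x_1)}$.

In particular, if $M$ is not compact, every $f$ supported in $B_{t_1}(x_1)$ is determined by the restriction of $u$ to any neighborhood of the point $(t_1,x_1)$.
\end{cor}

All metrics of $\M$ are complete in case (II) with $M=\R^n$ and $\mathsf c_+<\infty$. By the finite speed of propagation the radius $t_1$ cannot be increased.

\begin{cor}[\textbf{a short window determines the earlier record}]\label{CorRecord}
Let $g\in\G$ and let $U\subset M$ be a connected open set containing a geodesic of length $t_1>0$ which ends at $x_1$. Let $P_gu=0$ in $\R\times U$ and $u=0$ for $t<0$. If $u$ vanishes near $(t_1,x_1)$, then $u$ vanishes near $(-\infty,t_1]\times\{x_1\}$.
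\end{cor}

Nothing is assumed outside $U$. Thus the last corollary applies to the difference of two waves scattered by unknown obstacles or inclusions located in $M\setminus U$.

\begin{rem}
None of these statements holds for all metrics. Corollaries \ref{CorSource} and \ref{CorRecord} fail in Euclidean $\R^3$ by Huygens' principle, and Corollary \ref{CorControl} fails on a flat torus controlled from a strip, by separation of variables. Our proof does not exhibit an element of $\G$, and we do not treat rays reflected at a boundary.
\end{rem}

\section{Preliminary results}\label{sec:prelim}

\subsection{Unique continuation and analytic wave front sets}\label{sub:known}

We use Tataru's theorem \cite{Ta} in its global form, see \cite{KKL}, \cite{LL}. It extends to distributions by convolution in $t$.

\begin{theo}\label{Tataru}
Let $g\in\M$, let $U\subset M$ be open and connected, with intrinsic distance $d_U$, and let $\omega\subset U$ be open and nonempty. If $P_gu=0$ in $(t_0-R,t_0+R)\times U$ and $u=0$ in $(t_0-R,t_0+R)\times\omega$, then $u=0$ in the set where $|t-t_0|+d_U(x,\omega)<R$.
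\end{theo}

We also use Holmgren's theorem for distributions \cite[Theorem 8.6.5]{Ho2} and the following standard facts. For $z\in\R^d$ and $\alpha=(z',\zeta)\in\R^d\times(\R^d\setminus\{0\})$ set
\begin{equation}\label{Phi}
\Phi(z,\alpha)=-(z-z')\cdot\zeta+\tfrac i2(z-z')^2.
\end{equation}

\begin{theo}\label{facts}
Let $f$ be an $L^2$ function near $z_0\in\R^d$, let $\alpha_0=(z_0,\zeta_0)$ with $\zeta_0\neq0$, and let $\chi$ be a smooth cutoff with small support, equal to $1$ near $z_0$.

\noindent i) If $q(z,\alpha,\lambda)$ is an analytic symbol, elliptic at $(z_0,\alpha_0)$, and
$\int e^{i\lambda\Phi}q\chi f\,dz=O(e^{-c\lambda})$ uniformly for real $\alpha$ near $\alpha_0$, then $\alpha_0\notin\WF(f)$.

\noindent ii) Let $\alpha_0\notin\WF(f)$. Let $\Psi_0$ be holomorphic in a complex neighborhood $V$ of $z_0$, with $d\Psi_0(z_0)=-\zeta_0$ and $\im\Psi_0(z)\geq c|z-z_0|^2$ for real $z$. Then
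\[
\left|\int e^{i\lambda\Psi}q\chi f\,dz\right|\leq Ce^{-c\lambda}\sup_V|q|
\]
for all holomorphic $q$ and all holomorphic $\Psi$ with $\sup_V|\Psi-\Psi_0|$ small enough.

\noindent iii) If $f$ vanishes on one side of an analytic hypersurface through $z_0$ with conormal $\zeta_0$, and $\alpha_0\notin\WF(f)$, then $f$ vanishes near $z_0$.

\noindent iv) If $g$ is analytic and $P_gu=0$ in an open set, then in that set $\WF(u)$ is invariant under the null bicharacteristic flow of $P_g$.
\end{theo}

For i) and ii) we refer to \cite[Section 6]{Sj}, and for the equivalence of the various definitions of $\WF$ to \cite{Bo}. The uniformity in ii) is seen from Sato's definition: near $z_0$ the function $f$ is a finite sum of boundary values from wedges with directions $Y$ such that $Y\cdot\zeta_0<0$, and moving the integration in such a direction makes $\im\Psi_0$ strictly positive. Item iii) is \cite[Theorem 8.5.6]{Ho2}, and iv) is in \cite{Ho1} and \cite[Section 9]{Sj}.

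\subsection{Reflection of analytic singularities at a weak interface}\label{sub:refl}

Let $g\in\M$ be analytic, let $x_0\in M$ and let $r$ be smaller than the injectivity radius at $x_0$. For an integer $N\geq2$ and $\varepsilon>0$ set
\begin{equation}\label{theta}
\theta(x)=1+\varepsilon\left(r^2-d_g(x,x_0)^2\right)_+^N.
\end{equation}
The metric $\theta g$ is of class $C^{N-1}$. It is analytic up to the boundary on both sides of the sphere $S=\partial B_r(x_0)$, and it equals $g$ outside $B_r(x_0)$. Let $\nu$ be the outer unit normal to $S$ and let $\Sigma=\R\times S$.

Fix $p=(t_*,y)\in\Sigma$ and $w\in T_yS$ with $|w|<1$, and set
\begin{equation}\label{lifts}
\zeta_0=dt-w^\flat\in T_p^*\Sigma,\qquad e_\pm=w\pm\sqrt{1-|w|^2}\,\nu.
\end{equation}
Four germs of light rays $(t,x(t))$ of $\theta g$ start or end at $p$ with velocity $e_+$ or $e_-$. We call them the \emph{branches} at $(p,\zeta_0)$. The \emph{outer} branches are those with velocity $e_+$ and $t>t_*$, and with velocity $e_-$ and $t<t_*$. The \emph{inner} branches are those with velocity $e_+$ and $t<t_*$, and with velocity $e_-$ and $t>t_*$. A branch is \emph{regular} for $u$ if
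\[
\left(t,x(t);\,dt-\dot x(t)^\flat\right)\notin\WF(u)
\]
at all its points close to $p$ and different from $p$. Here $\flat$ refers to $\theta g$.

\begin{theo}\label{reflection}
Let $u$ be an $H^2$ solution of $P_{\theta g}u=0$ near $p$. If one inner and one outer branch at $(p,\zeta_0)$ are regular for $u$, then
\[
(p,\zeta_0)\notin\WF(u|_\Sigma)\cup\WF(\partial_\nu u|_\Sigma).
\]
\end{theo}

The proof is in Subsection \ref{app:refl}. The essential case is that of two branches with the same velocity, which form one ray crossing $\Sigma$. In that case the statement would be false for $\varepsilon=0$.

\subsection{A lemma on closed geodesics}\label{sub:geod}

We shall place the ball $B_r(x_0)$ at a point which the geodesic visits only once. The next lemma, an elementary substitute for the bumpy metric theorem \cite{An}, makes this possible. Its proof is in Subsection \ref{app:geod}.

\begin{lem}\label{simple}
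Let $g\in\M$ and let $\gamma:[a,b]\to M$ be a unit speed geodesic. Then there are $\tilde g\in\M$ arbitrarily close to $g$ and a unit speed geodesic $\tilde\gamma:[a,b]\to M$ of $\tilde g$, arbitrarily close to $\gamma$ in $C^1$, such that $\tilde\gamma(t)=\tilde\gamma(t')$ for only finitely many pairs $t\neq t'$.
\end{lem}

\section{Proof of the Main Theorem}\label{sec:proof}

The argument is divided into three steps.

\begin{description}
\item[First step] We define $\G$ in such a way that a counterexample for a metric of $\G$ persists, with the same bounds, for all nearby metrics.
\item[Second step] In Proposition \ref{prop-ball} we show that, for the metrics of Subsection \ref{sub:refl}, the zeros of a solution advance along the ray by a definite amount.
\item[Third step] We compare the two facts and obtain a contradiction.
\end{description}

\subsection{Step 1}

Fix a countable base of relatively compact open subsets of $\R\times M$ and let $\mathcal B$ be the family of their finite unions. Every neighborhood of a compact set contains the closure of an element of $\mathcal B$ which contains that set.

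Consider the countably many quintuples $\mathbf q=(Q,Q_e,Q_0,Q_1,K)$, where $K\in\N$, the four sets belong to $\mathcal B$, and $Q_e,Q_0,Q_1\Subset Q$. Let $\F(\mathbf q)$ be the set of $g\in\M$ for which the equation $P_gv=0$ has a solution $v\in H^2(Q)$ such that
\begin{subequations}\label{bounds}
\begin{gather}
\|v\|_{H^2(Q)}\leq K,\qquad \|\partial_t^kv\|_{L^2(Q_e)}\leq K^{k+1}k!\quad\hbox{for all }k\geq0,\\
v=0\ \hbox{ in }Q_0,\qquad\|v\|_{L^2(Q_1)}\geq1.
\end{gather}
\end{subequations}

\begin{lem}\label{closed}
Let $g_j\in\F(\mathbf q)$ and assume that the coefficients of $P_{g_j}$ converge locally uniformly to those of an operator $P$. Then $Pv=0$ has a solution $v\in H^2(Q)$ satisfying \eqref{bounds}.
\end{lem}

\begin{proof}
A subsequence of the corresponding solutions $v_j$ converges weakly in $H^2(Q)$ and, by Rellich's theorem, strongly in $L^2(Q_1)$. The equation and all the conditions \eqref{bounds} pass to the limit.
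\end{proof}

In particular $\F(\mathbf q)$ is closed, so its boundary in $\M$ is closed and nowhere dense. We define the residual set
\[
\G=\M\setminus\bigcup_{\mathbf q}\partial\F(\mathbf q).
\]
If $g\in\G$ belongs to some $\F(\mathbf q)$, then it is an interior point of $\F(\mathbf q)$.

\subsection{Step 2}

\begin{prop}\label{prop-ball}
Let $g\in\M$ be analytic and let $\gamma:[a,b]\to M$, $a<0<b$, be a unit speed geodesic such that $\gamma(t)\neq x_0:=\gamma(0)$ for $t\neq0$. Let $\delta>0$ and let $Q$, $Q_e\subset Q$ and $Q_0\subset Q$ be open sets such that
\begin{subequations}\label{geom}
\begin{gather}
(t+s,\gamma(t))\in Q\quad\hbox{for }t\in[a,b],\ |s|\leq\delta,\label{geom-a}\\
(t+s,\gamma(t))\in Q_e\quad\hbox{for }t\in\{a,b\},\ |s|\leq\delta,\label{geom-b}\\
(0,x_0)\in Q_0,\qquad(-\delta,\delta)\times B_\delta(x_0)\subset Q.\label{geom-c}
\end{gather}
\end{subequations}
Then the following holds for all sufficiently small $r>0$. Let $\theta$ be given by \eqref{theta}, with any $N\geq2$ and $\varepsilon>0$. If $u\in H^2(Q)$ solves $P_{\theta g}u=0$, is analytic in time at every point of $Q_e$ and vanishes in $Q_0$, then
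\begin{equation}\label{cone}
u=0\quad\hbox{in}\quad\left\{(t,x):|t|+d_g(x,x_0)<\delta/2\right\}.
\end{equation}
\end{prop}

\begin{proof}
We use normal coordinates centered at $x_0$, and write $e=\dot\gamma(0)$, $B=B_r(x_0)$, $S=\partial B$ and $Z=\R\times\overline B$. We take $r\leq\delta/4$.

\medskip
\textbf{Regular outer branches.} First, $u$ is analytic in $Q_e\setminus Z$. Indeed, by \eqref{timean} the series $V(s,t,x)=\sum_k(is)^k\partial_t^ku(t,x)/k!$ converges locally in $L^2$ for small $|s|$. Outside $Z$ it satisfies $(\partial_s^2+\partial_t^2)V=0$ and $P_gV=0$, hence the elliptic equation with analytic coefficients
\[
(2\partial_s^2+\partial_t^2+A_g)V=0.
\]
So $V$ is analytic, and $u=V|_{s=0}$.

Next, there is $\eta>0$ such that the following holds for all small $r$. Consider a light ray of $g$ through a point $(t_*,y)$, with $|t_*|\leq\delta$ and $y\in S$, whose velocity $e'$ at this point is transversal to $S$ and satisfies $|e'-e|<\eta$.
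\begin{itemize}
\item If $e'$ points outward, the ray stays in $Q\setminus Z$ for $t_*<t\leq t_*+b$ and lies in $Q_e$ at $t=t_*+b$.
\item If $e'$ points inward, the ray stays in $Q\setminus Z$ for $t_*+a\leq t<t_*$ and lies in $Q_e$ at $t=t_*+a$.
\end{itemize}
The assertions on $Q$ and $Q_e$ follow from \eqref{geom-a}, \eqref{geom-b} and the continuous dependence of geodesics on their data. To see that the ray avoids $Z$, fix a small $s_0>0$. For $|t-t_*|\leq s_0$ we use the strict convexity of $d_g(\cdot,x_0)^2$ along geodesics near $x_0$. For $|t-t_*|\geq s_0$ we use the fact that $\gamma(s)$ stays at a positive distance from $x_0$ for $|s|\geq s_0$.

In $Q\setminus Z$ we have $P_gu=0$. Therefore Theorem \ref{facts} iv) gives:
\begin{equation}\label{outer}
\begin{gathered}
\hbox{every outer branch at a point of }[-\delta,\delta]\times S\\
\hbox{whose velocity is within $\eta$ of $e$ is regular for $u$.}
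\end{gathered}
\end{equation}

\medskip
\textbf{Choice of a time function.} Let $\vartheta\in(0,1)$ and set
\[
\varphi(x)=\vartheta\,e\cdot x,\qquad\sigma(t,x)=t-\varphi(x).
\]
Since $\nabla\varphi(x_0)=\vartheta e$, for small $r$ we have $|\nabla\varphi|<1$ in $\overline B$. At $y\in S$ write $\nabla\varphi=w+k\nu$ with $w$ tangent to $S$. Then $|w|<1$ and the restriction of $d\sigma$ to $\Sigma=\R\times S$ is $dt-w^\flat$. Let $e'$ be the vector $e_+$ of \eqref{lifts} if $k\geq0$, and $e_-$ otherwise. Then
\[
|e'-\nabla\varphi|=\sqrt{1-|w|^2}-|k|\leq\sqrt{1-|\nabla\varphi|^2}.
\]
We fix $\vartheta$ close to $1$ and then take $r$ small, so that $|e'-e|<\eta$ for every $y\in S$. By \eqref{outer}, at every point $p\in[-\delta,\delta]\times S$ one outer branch at $(p,d\sigma|_\Sigma)$ is regular. Finally, since $|\varphi|\leq r$ in $\overline B$, for small $r$ we have
\begin{equation}\label{start}
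Z\cap\{\sigma=0\}\subset Q_0,\qquad Z_1:=Z\cap\{|\sigma|\leq\delta-r\}\subset[-\delta,\delta]\times\overline B\subset Q.
\end{equation}
None of the conditions imposed on $r$ involves $N$, $\varepsilon$ or $u$.

\medskip
\textbf{The support of $u$ does not meet $Z_1$.} Assume the contrary, and let $p$ minimize $|\sigma|$ on the compact set $Z_1\cap\supp u$. By \eqref{start}, $\sigma_*:=\sigma(p)\neq0$, and
\begin{equation}\label{zero}
Z\cap\{|\sigma|<|\sigma_*|\}\cap\supp u=\emptyset.
\end{equation}
As $\theta\geq1$ and $|\nabla\varphi|<1$, the level sets of $\sigma$ in $Z$ are noncharacteristic for $P_{\theta g}$. By Holmgren's theorem $p$ cannot lie in $\R\times B$. Thus $p\in\Sigma$.

Along each branch at $(p,d\sigma|_\Sigma)$ we have $d\sigma/dt=1-g(\nabla\varphi,e_\pm)>0$ at $p$. Hence, near $p$, one inner branch lies in $Z\cap\{|\sigma|<|\sigma_*|\}$: the one in the past of $p$ if $\sigma_*>0$, and the one in the future of $p$ if $\sigma_*<0$. By \eqref{zero} this branch is regular. One outer branch is also regular, so Theorem \ref{reflection} gives
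\[
(p,d\sigma|_\Sigma)\notin\WF(u|_\Sigma)\cup\WF(\partial_\nu u|_\Sigma).
\]
By \eqref{zero} both traces vanish, near $p$, on one side of the hypersurface $\{\sigma=\sigma_*\}$ of $\Sigma$. By Theorem \ref{facts} iii) they vanish in a full neighborhood of $p$ in $\Sigma$. The hypersurface $\Sigma$ is noncharacteristic and the coefficients are analytic up to $\Sigma$ from either side. Holmgren's theorem, applied on each side, shows that $u=0$ near $p$. This contradicts $p\in\supp u$.

\medskip
\textbf{Conclusion.} Since $r\leq\delta/4$, we have shown that $u$ vanishes near $[-\delta/2,\delta/2]\times\overline B$. Outside $Z$ the operators $P_{\theta g}$ and $P_g$ coincide. Hence $P_gu=0$ in $(-\delta/2,\delta/2)\times B_\delta(x_0)$, and Theorem \ref{Tataru} yields \eqref{cone}.
\end{proof}

\subsection{Step 3}

Let $g\in\G$, $\Gamma(t)=(t,\gamma(t))$ and $u$ be as in Theorem \ref{MainTheo}, and assume that $\Gamma$ meets both $\supp u$ and its complement. Let $O$ be a neighborhood of $\Gamma$ where $P_gu=0$, and let $O_e$ be a neighborhood of the two ends where an estimate \eqref{timean} holds. Choose $Q,Q_e\in\mathcal B$ with
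\[
\Gamma\subset Q\Subset O,\qquad\{\Gamma(a),\Gamma(b)\}\subset Q_e\Subset O_e\cap Q.
\]
Then choose $\delta>0$ so that the cylinder $[t-2\delta,t+2\delta]\times\overline{B_{2\delta}(\gamma(t))}$ is a compact subset of $Q$ for all $t\in[a,b]$, and of $Q_e$ for $t\in\{a,b\}$.

Since $[a,b]$ is connected, there are $t_0\in(a,b)$ and $t_1\in[a,b]$ such that
\[
\Gamma(t_0)\notin\supp u,\qquad\Gamma(t_1)\in\supp u,\qquad|t_0-t_1|<\delta/8.
\]
Choose $Q_0,Q_1\in\mathcal B$ with $\Gamma(t_0)\in Q_0\Subset Q\setminus\supp u$ and
\begin{equation}\label{Q1}
\Gamma(t_1)\in Q_1\Subset\left\{(t,x):|t-t_0|+d_g(x,\gamma(t_0))<\delta/4\right\}.
\end{equation}

Let $v$ be the convolution of $u$ in $t$ with a mollifier of small support. Near $\overline Q$ it solves $P_gv=0$. It is smooth there, because all its time derivatives belong to one and the same local Sobolev space and $(\partial_t^2+A_g)v=2\partial_t^2v$. It vanishes in $Q_0$ and satisfies \eqref{timean} in $Q_e$. If the support of the mollifier is small enough, $v$ is not identically zero in $Q_1$. A multiple of $v$ therefore satisfies \eqref{bounds} for some $K\in\N$. Thus $g\in\F:=\F(Q,Q_e,Q_0,Q_1,K)$ and, since $g\in\G$, it is an interior point of $\F$.

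By Lemma \ref{simple} there are an interior point $\tilde g$ of $\F$, a geodesic $\tilde\gamma$ of $\tilde g$ and a number $\hat t\in(a,b)$, as close as we wish to $g$, $\gamma$ and $t_0$, such that $\tilde\gamma$ passes through $x_0:=\tilde\gamma(\hat t)$ only at $t=\hat t$. Let $\hat g\in\M$ be analytic and close to $\tilde g$, and let $\hat\gamma$ be the unit speed geodesic of $\hat g$ with the same position and direction as $\tilde\gamma$ at $\hat t$. Then $\hat g$ is an interior point of $\F$. Moreover $\hat\gamma$ is close to $\tilde\gamma$ in $C^1([a,b])$, so it too passes through $x_0$ only at $t=\hat t$.

If these approximations are close enough, then, by the choice of $\delta$, the conditions \eqref{geom} hold for $\hat g$ and $\hat\gamma$ after the translation of time which takes $\hat t$ to $0$. Also, by \eqref{Q1},
\begin{equation}\label{Q1bis}
Q_1\subset\left\{(t,x):|t-\hat t|+d_{\hat g}(x,x_0)<\delta/2\right\}.
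\end{equation}
Fix a radius $r$ for which Proposition \ref{prop-ball} applies to $\hat g$, and a compact neighborhood $H$ of the closed ball of radius $r$ about $x_0$.

As $\hat g$ is an interior point of $\F$, there are $m\geq1$ and $\varepsilon_0>0$ such that $\theta'\hat g\in\F$ for every smooth $\theta'$ with $\supp(\theta'-1)\subset H$ and $\|\theta'-1\|_{C^m}<\varepsilon_0$. Define $\theta$ by \eqref{theta}, for the metric $\hat g$, with $N=m+1$ and with $\varepsilon$ so small that $\|\theta-1\|_{C^m}<\varepsilon_0$. By mollification $\theta$ is the limit in $C^m$ of functions $\theta'$ of the above kind. By \eqref{conformal} and Lemma \ref{closed}, the equation $P_{\theta\hat g}v=0$ has a solution $v\in H^2(Q)$ satisfying \eqref{bounds}.

Proposition \ref{prop-ball} and \eqref{Q1bis} now give $v=0$ in $Q_1$, whereas $\|v\|_{L^2(Q_1)}\geq1$. This contradiction proves Theorem \ref{MainTheo}. $\square$

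\section{Proofs of the Corollaries}\label{sec:cor}

\textbf{Proof of Corollary \ref{CorControl}.} Let $u$ solve \eqref{control} and let its final state be spectrally analytic. Extend $u$ by zero for $t<0$, and for $t>T$ by the solution $\tilde u$ of $P_g\tilde u=0$ in $\R\times M$ with the same state at time $T$. Then $P_gu=0$ in $\R\times(M\setminus\overline\omega)$. By the spectral theorem $t\mapsto\tilde u(t)\in L^2(M)$ extends holomorphically to a strip about the real axis. Hence $u$ is analytic in time at all points with $t>T$.

Since $T<L(\overline\omega)$, there is a unit speed geodesic $\gamma:[a,b]\to M\setminus\overline\omega$ with $a<0$ and $b>T$. The function $u$ vanishes near $(a,\gamma(a))$, so by Theorem \ref{MainTheo} it vanishes near $(b,\gamma(b))$. By analyticity in $t$, we get $\tilde u=0$ in $\R\times\omega'$ for a neighborhood $\omega'$ of $\gamma(b)$. Theorem \ref{Tataru} gives $\tilde u=0$, which is i).

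Item ii) follows by the usual duality, compare \cite{Ha2}. If \eqref{indiv} holds, the Hahn--Banach and Riesz theorems provide $h\in L^2((0,T)\times\omega)$ such that $\int_Mv(T)\phi\,d\mu_g=\int_0^T\!\int_Mhv\,d\mu_gdt$ for all smooth solutions $v$. For the corresponding solution of \eqref{control} an integration by parts gives
\[
\int_0^T\!\!\int_Mhv\,d\mu_gdt=\int_M\big(\partial_tu(T)v(T)-u(T)\partial_tv(T)\big)d\mu_g.
\]
Thus $(u(T),\partial_tu(T))=(0,\phi)$, contrary to i). $\square$

\bigskip

\noindent\textbf{Proof of Corollary \ref{CorSource}.} We may assume $f\neq0$. Set $\tau(x)=d_g(x,\supp f)$. The solution is even in $t$ and vanishes in the open set $\{|t|<\tau(x)\}$. We claim that
\begin{equation}\label{front}
(\tau(x),x)\in\supp u\quad\hbox{whenever }\tau(x)>0.
\end{equation}
Otherwise $u$ would vanish in $(-R,R)\times\omega$ for some $R>\tau(x)$ and some neighborhood $\omega$ of $x$. Theorem \ref{Tataru} would give $f=0$ in $B_R(x)$, against the definition of $\tau(x)$.

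Let $y\notin\supp f$ satisfy $d_g(y,x_1)=t_1$, and let $\gamma:[0,t_1]\to M$ be a minimizing geodesic from $y$ to $x_1$. The solution vanishes near both ends of the corresponding light segment, so by Theorem \ref{MainTheo} the segment does not meet $\supp u$. The continuous function $\tau(\gamma(t))-t$ is positive at $t=0$, and by \eqref{front} it has no zero. Hence $\tau(x_1)>t_1$, which is the first assertion. In a complete noncompact manifold there are points at every distance from $x_1$, so the second assertion follows by linearity. $\square$

\bigskip

\noindent\textbf{Proof of Corollary \ref{CorRecord}.} For $x\in U$ let $\tau(x)\geq0$ be the minimum of $t_1+1$ and $\inf\{t:(t,x)\in\supp u\}$. If $t<\tau(x)$, then $u=0$ in $(-\infty,t)\times\omega$ for a neighborhood $\omega$ of $x$. By Theorem \ref{Tataru} it follows that $\tau(x')\geq\tau(x)-d_U(x,x')$ for all $x,x'\in U$. So $\tau$ is continuous.

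Prolong the given geodesic slightly, to $\gamma:[a,t_1]\to U$ with $a<0$ and $\gamma(t_1)=x_1$. By Theorem \ref{MainTheo} the corresponding light segment does not meet $\supp u$. Hence $\tau(\gamma(t))-t$ has no zero in $[a,t_1]$. It is positive at $t=a$, and therefore $\tau(x_1)>t_1$. $\square$

\section{Appendix}\label{sec:app}

\subsection{Proof of Theorem \ref{reflection}}\label{app:refl}

Set $\rho=r-d_g(\cdot,x_0)$, so that $\rho>0$ inside the ball. We use analytic coordinates $(z,\rho)$ near $p=(z_0,0)$, where $z=(t,y)$ and $y$ is constant along the radial geodesics. Then $g=d\rho^2+g_\rho$ and
\[
A_g=\partial_\rho^2+m_1\partial_\rho+A',
\]
where $m_1$ is analytic and $A'$ is a second order operator in $y$, with analytic coefficients, principal part $\sum g_\rho^{jk}\partial_{y_j}\partial_{y_k}$ and no term of order zero. By \eqref{conformal} the equation reads
\begin{equation}\label{eqcoord}
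\partial_\rho^2u+\left(m_1+(\kappa-1)\frac{\partial_\rho\theta}{\theta}\right)\partial_\rho u+A'u-\theta\,\partial_t^2u=0.
\end{equation}
On the outer side $\theta=1$. On the inner side
\begin{equation}\label{beta}
\theta=1+\varepsilon\rho^N(2r-\rho)^N=1+\beta\rho^N+O(\rho^{N+1}),\qquad\beta=\varepsilon(2r)^N>0.
\end{equation}
Each of the two operators extends analytically across $\rho=0$. Since $u\in H^2$, the traces $u_0=u|_{\rho=0}$ and $u_1=\partial_\rho u|_{\rho=0}$ are the same from both sides. Set $\alpha_0=(z_0,\zeta_0)$.

\medskip
\textbf{A beam along a branch.} Fix a branch and let $P$ be the analytic wave operator of its side. The branch is transversal to $\Sigma$, so we can parametrize it by $\rho$. We write it as $(z(\rho),\rho)$ and denote by $\Xi(\rho)$ the covector $dt-\dot x^\flat$ along it. With $\Phi$ as in \eqref{Phi}, let $\psi(z,\rho,\alpha)$ be the holomorphic solution, near $(z_0,0,\alpha_0)$, of
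\[
(\partial_\rho\psi)^2=\theta(\partial_t\psi)^2-\sum g_\rho^{jk}\partial_{y_j}\psi\,\partial_{y_k}\psi,\qquad\psi|_{\rho=0}=\Phi,
\]
whose differential in $(z,\rho)$ at $(z_0,0,\alpha_0)$ is $-\Xi(0)$. It exists by the Cauchy--Kovalevskaya theorem, because at this point the right hand side equals $1-|w|^2>0$.

For $\alpha=\alpha_0$ the characteristic issuing from $z_0$ is the real branch itself. Along it $\psi=0$ and $d\psi=-\Xi(\rho)$. Moreover $\im\partial_z^2\psi$ is the identity matrix for $\rho=0$. By Taylor's formula in $z$, for real $(z,\rho)$ near $p$ and real $\alpha$ near $\alpha_0$,
\begin{equation}\label{impsi}
\im\psi(z,\rho,\alpha)\geq c|z-z(\rho)|^2-C|\alpha-\alpha_0|.
\end{equation}
By the analytic WKB theorem \cite[Th\'eor\`eme 9.3]{Sj}, in which $\alpha$ is treated as an additional variable, the formal solution $\mathsf a(z,\rho,\alpha,\lambda)$ of the transport equations with $\mathsf a|_{\rho=0}=1$ is an analytic symbol of order $0$. Thus $W=e^{i\lambda\psi}\mathsf a$ satisfies
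\begin{equation}\label{WKB}
PW=e^{i\lambda\psi}O(e^{-c\lambda}),\qquad W|_{\rho=0}=e^{i\lambda\Phi},\qquad\partial_\rho W|_{\rho=0}=e^{i\lambda\Phi}\Lambda,
\end{equation}
where $\Lambda=(i\lambda\partial_\rho\psi+\partial_\rho\mathsf a)|_{\rho=0}$ is an analytic symbol of order $1$.

\medskip
\textbf{The relation given by a regular branch.} Let $\chi(z)$ be a cutoff with small support, equal to $1$ near $z_0$, and let $\mu(z)$ be the positive analytic density induced by $\mu_g\,dt$ on $\Sigma$. We claim that, if the branch is regular, then
\begin{equation}\label{relation}
\int e^{i\lambda\Phi}(u_1-\Lambda u_0)\,\chi\mu\,dz=O(e^{-c\lambda})
\end{equation}
uniformly for real $\alpha$ near $\alpha_0$.

We give the proof for an inner branch; for an outer one replace $\rho$ by $-\rho$. Fix $\rho_0>0$ so small that $\chi=1$ near $z(\rho)$ for $0\leq\rho\leq2\rho_0$, and that $(X_0,\Xi(\rho_0))\notin\WF(u)$, where $X_0=(z(\rho_0),\rho_0)$. We cut off in $\rho$ by the entire function
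\[
E(\rho)=\sqrt{\frac\lambda\pi}\int_{\rho}^{\infty}e^{-\lambda(s-\rho_0)^2}ds,
\]
and apply Green's formula to $u$ and $\chi EW$ in $\{0<\rho<2\rho_0\}$. Recall that $P$ is formally symmetric with respect to $\mu_{\theta g}\,dt$, and that $\theta=1$ on $\Sigma$.

The numbers $E(0)-1$, $E'(0)$, $E(2\rho_0)$ and $E'(2\rho_0)$ are $O(\lambda^{1/2}e^{-\lambda\rho_0^2})$. By \eqref{impsi} and \eqref{WKB}, for $\alpha$ close to $\alpha_0$ the boundary terms equal, up to the sign and to an error $O(e^{-c\lambda})$, the left hand side of \eqref{relation}. Since $Pu=0$, the volume term is the integral of $u$ against
\[
P(\chi EW)=\chi E\,PW+[P,\chi](EW)+\chi[P,E]W.
\]
The first term is exponentially small by \eqref{WKB} and \eqref{impsi}. So is the second, by \eqref{impsi}, since $z(\rho)$ stays away from $\supp d\chi$. The third has the form $\chi qe^{i\lambda\Psi}$, where
\[
\Psi=\psi+i(\rho-\rho_0)^2
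\]
and $q$ is holomorphic and bounded by a power of $\lambda$. For $\alpha=\alpha_0$ we have $d\Psi(X_0)=-\Xi(\rho_0)$ and $\im\Psi(X)\geq c|X-X_0|^2$ for real $X=(z,\rho)$. Hence, for $\alpha$ close to $\alpha_0$, the third term is exponentially small outside a small neighborhood of $X_0$, and the contribution of this neighborhood is $O(e^{-c\lambda})$ by Theorem \ref{facts} ii). This proves \eqref{relation}.

\medskip
\textbf{The reflection coefficient.} Let $\Lambda^{\rm in}$ and $\Lambda^{\rm out}$ be the symbols of the two regular branches. We claim that $\Lambda^{\rm in}-\Lambda^{\rm out}$ is an elliptic analytic symbol, of order $1$ or $1-N$.

If the branches have different velocities, the values of $\partial_\rho\psi$ at $(z_0,0,\alpha_0)$ are opposite and nonzero. The difference is then elliptic of order $1$.

Assume that they have the same velocity. For each of them write $W=\exp\sum_{k\geq0}\lambda^{1-k}S_k$ in the sense of formal series. Then $S_0=i\psi$, $S_k|_{\rho=0}=0$ for $k\geq1$, and $\Lambda=\sum_k\lambda^{1-k}\partial_\rho S_k|_{\rho=0}$. With $S_{-1}=0$, the coefficient of $\lambda^{2-k}$ in \eqref{eqcoord} gives
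\begin{multline}\label{riccati}
\sum_{j+l=k}\Big(\partial_\rho S_j\,\partial_\rho S_l+g_\rho(\nabla_yS_j,\nabla_yS_l)-\theta\,\partial_tS_j\,\partial_tS_l\Big)\\
+\left(\partial_\rho^2+\Big(m_1+(\kappa-1)\frac{\partial_\rho\theta}\theta\Big)\partial_\rho+A'-\theta\,\partial_t^2\right)S_{k-1}=0.
\end{multline}
The functions $\xi=\partial_\rho S_0|_{\rho=0}$ and $\varpi=\partial_tS_0|_{\rho=0}$ of $(z,\alpha)$ are the same for the two branches, and
\begin{equation}\label{values}
\xi^2=-(1-|w|^2),\qquad\varpi^2=-1\qquad\hbox{at }(z_0,\alpha_0).
\end{equation}
Set $D_k=S_k^{\rm in}-S_k^{\rm out}$, so that $D_k|_{\rho=0}=0$ for all $k\geq0$. We show by induction that
\begin{equation}\label{Dk}
\partial_\rho D_k=d_k(z,\alpha)\,\rho^{N-k}+O(\rho^{N-k+1}),\qquad0\leq k\leq N.
\end{equation}

Subtract the two equations \eqref{riccati}. The terms containing $D_k$ can be written as $X_kD_k$, where $X_k$ is a holomorphic vector field whose $\partial_\rho$ component equals $2\xi\neq0$ on $\rho=0$. Comparing Taylor coefficients in $\rho$, we see that an equation $X_kD_k=\gamma_k\rho^j+O(\rho^{j+1})$, with $\gamma_k=\gamma_k(z,\alpha)$, implies $\partial_\rho D_k=(2\xi)^{-1}\gamma_k\rho^j+O(\rho^{j+1})$.

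For $k=0$ we have $X_0D_0=(\theta-1)(\partial_tS_0^{\rm in})^2$. By \eqref{beta} this gives \eqref{Dk} with
\[
2\xi d_0=\beta\varpi^2.
\]
Let $1\leq k\leq N$. The terms which contain the factor $\theta-1$ are $O(\rho^{N-k+1})$. By the induction hypothesis, so are those which contain some $D_j$, $j<k$, differentiated at most once in $\rho$. There remain
\[
\partial_\rho^2D_{k-1}=(N-k+1)d_{k-1}\rho^{N-k}+O(\rho^{N-k+1})
\]
and $(\kappa-1)\theta^{-1}\partial_\rho\theta\,\partial_\rho S_{k-1}^{\rm in}$. The latter equals $(\kappa-1)N\beta\xi\rho^{N-1}+O(\rho^N)$ if $k=1$, and is $O(\rho^{N-k+1})$ if $k\geq2$. Hence \eqref{Dk} holds with
\[
2\xi d_1=-N\big(d_0+(\kappa-1)\beta\xi\big),\qquad2\xi d_k=-(N-k+1)d_{k-1}\quad(2\leq k\leq N).
\]
It follows that
\[
d_N=\frac{(-1)^NN!\,\beta}{(2\xi)^{N+1}}\left(\varpi^2+2(\kappa-1)\xi^2\right).
\]
By \eqref{values} the last factor equals $-1-2(\kappa-1)(1-|w|^2)$ at $(z_0,\alpha_0)$, and this is not zero because $\kappa\geq1$. By \eqref{Dk} the first $N$ coefficients of the analytic symbol $\Lambda^{\rm in}-\Lambda^{\rm out}$ vanish identically, and the next one is $d_N$. So this symbol is elliptic of order $1-N$, and the claim is proved.

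\medskip
\textbf{Conclusion.} Subtracting the relations \eqref{relation} for the two regular branches we obtain
\[
\int e^{i\lambda\Phi}\left(\Lambda^{\rm in}-\Lambda^{\rm out}\right)\mu\,\chi u_0\,dz=O(e^{-c\lambda})
\]
for real $\alpha$ near $\alpha_0$. By Theorem \ref{facts} i), $\alpha_0\notin\WF(u_0)$. By Theorem \ref{facts} ii) the term containing $u_0$ in \eqref{relation} is then $O(e^{-c\lambda})$, hence so is the term containing $u_1$. A second application of Theorem \ref{facts} i) gives $\alpha_0\notin\WF(u_1)$. $\square$

\subsection{Proof of Lemma \ref{simple}}\label{app:geod}

Call a unit speed geodesic \emph{short} if it is periodic with a period not larger than $b-a$. Let $\gamma$ not be short, and let $\gamma(t)=\gamma(t')$ with $a\leq t<t'\leq b$. Then $\dot\gamma(t)\neq\dot\gamma(t')$. Also $\dot\gamma(t)\neq-\dot\gamma(t')$, since otherwise $\dot\gamma$ would vanish at $(t+t')/2$. The two velocities are thus linearly independent, so such pairs $(t,t')$ are isolated. They cannot accumulate on the diagonal, and therefore they are finite in number. It is enough, then, to find $\tilde g$ and $\tilde\gamma$ such that $\tilde\gamma$ is not short.

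We may assume that $\gamma$ and all nearby geodesics of $g$ are short, for otherwise we take $\tilde g=g$. Let $\ell$ be the least period of $\gamma$ and set $k=(\lfloor(b-a)/\ell\rfloor+1)!$. The $k$-th iterate of the Poincar\'e map of $\gamma$ is the identity near its fixed point. Consequently every normal Jacobi field along $\gamma$ has period $k\ell$.

Choose a point of the closed curve $\gamma$ which is not a self-intersection. Let $q$ be the squared distance from the curve, multiplied by a nonnegative cutoff which equals $1$ at that point and has small support. Then $q$ and $dq$ vanish on $\gamma$. The Hessian $\mathcal H$ of $q$ is nonnegative along $\gamma$, annihilates $\dot\gamma$, and is positive definite on the normal space along a subarc. For small $s$ the metric $g_s=e^{2sq}g$ belongs to $\M$. The curve $\gamma$ is a unit speed geodesic of $g_s$, with the same covariant derivative along it, and its Jacobi equation is
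\[
\ddot J+R(J,\dot\gamma)\dot\gamma-s\mathcal HJ=0,
\]
where $R$ is the curvature tensor of $g$.

Let $J_0\neq0$ be a normal solution for $s=0$, and let $J_s$ be the solution with the same initial data. If $s\neq0$ and $J_s$ has period $k\ell$, then Green's identity on $[0,k\ell]$ gives
\[
\int_0^{k\ell}g(\mathcal HJ_s,J_0)\,dt=0.
\]
This is impossible for small $s$, because the integral tends to $\int_0^{k\ell}g(\mathcal HJ_0,J_0)\,dt>0$ as $s\to0$. So, for small $s\neq0$, the $k$-th iterate of the Poincar\'e map of $\gamma$ for $g_s$ is not the identity near its fixed point. Hence $g_s$ has geodesics arbitrarily close to $\gamma$ which are not short. $\square$

\end{document}
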